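# The cost of high-order splitting: polynomially many exponentials suffice, and quadratically many are necessary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit real splitting methods that satisfy all order conditions through order $p$ with $O(p^6)$ exponentials. The classical constructions use exponentially many. We prove that every splitting of order $p$ has more than $(p+1)^2/4$ exponentials. We then study the cost of reaching error $\varepsilon$ at time $T$. With $L=\log(T/\varepsilon)$, the optimal number of exponentials is $TL^{1+o(1)}$ for $L\le T\le\varepsilon^{-1/3}$; the best previous upper bound was $TL^{4/3+o(1)}$. Finally, we show that the semiclassical Schrödinger equation with an analytic potential can be solved with a number of split steps polylogarithmic in $1/\hbar$.

## 1. Introduction

A *splitting* of length $N$ is a word
$$W(A,B)=e^{c_NX_N}\cdots e^{c_1X_1},\qquad X_j\in\{A,B\},$$
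whose coefficients do not depend on $A$ and $B$. They are real unless stated otherwise. Put $H=A+B$.

- The splitting has *order $p$* if $W(tA,tB)=e^{tH}+O(t^{p+1})$ for noncommuting indeterminates $A,B$. Let $N(p)$ be the least length of such a splitting.
- It is *$(T,\varepsilon)$-accurate* if $\|W(A,B)-e^{TH}\|\le\varepsilon$ for all skew-Hermitian matrices $A,B$ of norm at most $1$.
- Its *vertices* are $(x_j,y_j)$, $0\le j\le N$, where $x_j$ and $y_j$ are the sums of the coefficients of $A$ and of $B$ among $c_1,\dots,c_j$. It is *$R$-confined* if all $|x_j|,|y_j|\le RT$.

Throughout, $c$ and $C$ are positive constants that may change from line to line.

### Previous results

**Order.** The recursions of Yoshida [13] and Suzuki [12] give $N(p)=O(3^{p/2})$. The number of order conditions also grows exponentially [5]. This growth motivated the symmetric Zassenhaus methods [1]. Singh [11] showed that their cost is quadratic in the order for the one-dimensional semiclassical Schrödinger equation, and error bounds of all orders appear in [2]. Those methods exponentiate commutators, and their low cost depends on the structure of the equation. To my knowledge, neither a subexponential upper bound nor a superlinear lower bound on $N(p)$ was known.

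**Accuracy.** Put $L=\log(T/\varepsilon)$. Optimizing the order in Suzuki's recursion gives length $Te^{O(\sqrt L)}$ [3]. Murota, Dai and Koczor [10] recently introduced *polygon cancellation* and obtained
$$O\big((TL^{4/3}+L^2)\log^2L\big).$$
Their cancellation takes place in an auxiliary step size at fixed physical time. Their main theorem is an error bound and does not assert the classical order conditions.

In query models of Hamiltonian simulation, the lower bounds $\Omega(T)$ and $\Omega(\log(1/\varepsilon)/\log\log(1/\varepsilon))$ are known [3, 4]. Quantum signal processing achieves $O(T+L)$ queries [9].

### New results

**Theorem 1 (order).** For every $p\ge1$,
$$\left\lfloor\frac{(p+1)^2}{4}\right\rfloor+1\ \le\ N(p)\ \le\ (p+3)^6 .$$
The lower bound also holds for complex coefficients.

The upper bound comes from the following identity. Let $4\mid p$, and let $n$ be the power of two with $p^3/2<n\le p^3$. Put
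$$\rho(\alpha)=\prod_{l=1}^p\frac{\sin(l\alpha/2)}{l\sin(\alpha/2)},\qquad \alpha_a=\frac{2\pi a}{n},\qquad m_a=\frac{n}{2\gcd(a,n)},$$
$$\gamma_{a,j}=(-1)^{a-1}\rho(\alpha_a)\,\frac{\cos(j\alpha_a)-\cos((j+1)\alpha_a)}2 .$$
Let $S(z)=1+zH+\cdots$ be any formal series over an associative real or complex algebra such that $S(-z)=S(z)^{-1}$. Then
$$\prod_{a=1}^{n-1}\ \prod_{j=0}^{m_a-1}S(\gamma_{a,j}t)=e^{tH}+O(t^{p+1}).\tag{1}$$
The product is palindromic, has $(n^2-1)/3$ factors, and satisfies $|\gamma_{a,j}|\le1$.

Identity (1) applies to the Strang splitting of any number of operators. Through the action of a map on functions, it also applies to any smooth, consistent, symmetric one-step method for a nonlinear differential equation. In particular, separable Hamiltonians have explicit symplectic integrators of order $p$ with $O(p^6)$ stages.

For $p=1,2,4$ the lower bound equals $2,3,7$. These values are attained by the Lie, Strang and Yoshida methods.

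**Theorem 2 (accuracy).** Let $T\ge1$, and let $L=\log(T/\varepsilon)$ exceed a suitable absolute constant.

(a) There is a $3$-confined $(T,\varepsilon)$-accurate splitting of length at most $C(T+L)L\log^{14}L$.

(b) If $\varepsilon\le T^{-3}$, every $(T,\varepsilon)$-accurate splitting has length at least $cTL/\log L$.

(c) If $\varepsilon\le T^{-3}$ and $R\ge1$, every $R$-confined $(T,\varepsilon)$-accurate splitting has length at least $cL^2/(R\log^3L)$.

Parts (b) and (c) use accuracy only for $2\times2$ matrices.

Thus the optimal length is $TL^{1+o(1)}$ for $L\le T\le\varepsilon^{-1/3}$, with no restriction on the real coefficients. In particular, splittings cannot attain the additive scaling $T+L$ of quantum signal processing. Among $3$-confined splittings, the optimal length is $(T+L)L^{1+o(1)}$ throughout $1\le T\le\varepsilon^{-1/3}$.

The last result concerns the equation studied in [1, 11]. On the torus $(\mathbb R/2\pi\mathbb Z)^d$ let
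$$P=-i\hbar\nabla,\qquad A=-i|P|^2/\hbar,\qquad B=-iV/\hbar,\qquad \|f\|_s=\sum_k|\hat f(k)|e^{s|k|}.$$
Fixed-order error bounds lead to about $(\hbar\varepsilon)^{-1/p}$ steps [1, 8, 11].

**Theorem 3 (semiclassical propagation).** Fix $d$, $T$, $\mu>0$ and a real potential $V$ with $\|V\|_{2\mu}<\infty$. For all $\hbar,\varepsilon\in(0,1]$ there is a splitting of length $O(\log^{13}(2/(\hbar\varepsilon)))$ such that, for all $\psi$,
$$\|W(A,B)\psi-e^{TH}\psi\|_{L^2}\le\varepsilon\,\|e^{\mu|P|}\psi\|_{L^2}.$$

This covers all initial data with frequencies $O(1/\hbar)$.

The constructions are asymptotic, and I make no claim of efficiency at low orders. The exact growth of $N(p)$ remains open, as does the removal of confinement from Theorem 2(c).

## 2. Polygon cancellation

The next lemma is the polygon cancellation of [10], in the two forms we need. The zero-counting argument is theirs.

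**Lemma 4.** Let $n$ be even, and let $g$ be an even $2\pi$-periodic function with invertible values. Put
$$G=\prod_{a=1}^{n-1}g(2\pi a/n)^{(-1)^{a-1}}.$$

(i) Work modulo $t^{p+1}$. Suppose $g=1+\sum_{k=1}^pt^kg_k$, where $g_k$ is a trigonometric polynomial of degree at most $k\delta$. If $2p\delta<n$, then $G=g(0)$.

(ii) Suppose $g$ is matrix-valued and holomorphic on $|\operatorname{Im}\alpha|\le2$, with $\|g^{\pm1}\|\le e$ there. Then $\|G-g(0)\|\le Ce^{-n/2}$.

*Proof.* Let
$$\Pi(\theta)=\prod_{a=0}^{n-1}g(\theta+2\pi a/n)^{(-1)^{a-1}},$$
so that $\Pi(0)=g(0)^{-1}G$. At $\theta=\pi/n$, the factors $a$ and $n-1-a$ are mutually inverse, so the product cancels from the middle outwards. It still cancels if all exponents are negated. Cyclic rotations of a product equal to $1$ also equal $1$. Hence $\Pi=1$ at the $n$ points $(2k+1)\pi/n$ of a period.

(i) Products and inverses preserve the degree condition. Each coefficient of $\Pi-1$ therefore has degree less than $n/2$ and has $n$ zeros, so it vanishes.

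(ii) On $|\operatorname{Im}\theta|\le1$, Cauchy's estimate shows that each consecutive pair of factors has product $1+O(1/n)$. Thus $\|\Pi\|\le C$ there. The function $(\Pi(\theta)-1)/\cos(n\theta/2)$ is holomorphic and periodic, and its norm on the boundary is at most $C/\sinh(n/2)$. Apply the maximum principle at $\theta=0$. ∎

## 3. Exact order with polynomially many factors

We construct a polynomial family $g$ such that $g(0)=e^{tH}$ and every other value $g(\alpha_a)$ is a short composition of $S$. The steps follow the orbit of a circle rotation. The factor $\rho$ clears the small divisors of the rotation. Because $n$ is a power of two, every nontrivial rotation by $\alpha_a$ carries $0$ exactly to $\pi$ after finitely many steps.

Work modulo $t^{p+1}$, complexifying the algebra if necessary. With $q=e^{i\alpha}$,
$$\rho(\alpha)=\frac{q^{-p(p-1)/4}}{p!}\prod_{l=1}^p\frac{q^l-1}{q-1}.$$
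Thus $\rho$ is an even trigonometric polynomial of degree $p(p-1)/4$, with $\rho(0)=1$ and $|\rho|\le1$. Define
$$\gamma(\alpha,\theta)=\tfrac12\rho(\alpha)\big(\cos\theta-\cos(\theta+\alpha)\big),\qquad \delta=\tfrac14p(p-1)+1.$$
This has degree at most $\delta$ in $\alpha$ and degree $1$ in $\theta$. The difference of cosines is divisible by $q-1$. Hence, as a Laurent polynomial,
$$\gamma\ \text{ is divisible by }q^l-1\text{ for each }1\le|l|\le p.\tag{2}$$

**Lemma 5.** There is a series $\Phi=1+\sum_{k=1}^pt^k\Phi_k(\alpha,\theta)$ such that
$$\Phi(\alpha,\theta+\alpha)=S\big(t\gamma(\alpha,\theta)\big)\,\Phi(\alpha,\theta).\tag{3}$$
Each $\Phi_k$ is a trigonometric polynomial, even in each variable, of degree at most $k\delta$ in $\alpha$ and at most $k$ in $\theta$.

*Proof.* Write $S(z)=\sum_j z^jS_j$ and $\Phi_0=1$. Suppose $\Phi_0,\dots,\Phi_{k-1}$ have been constructed. The coefficient of $t^k$ in (3) reads
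$$\Phi_k(\alpha,\theta+\alpha)-\Phi_k(\alpha,\theta)=R_k,\qquad R_k:=\sum_{j=1}^k\gamma^jS_j\Phi_{k-j}=\sum_{|l|\le k}r_l(\alpha)e^{il\theta}.$$
Let $\tilde\Phi=\sum_{j<k}t^j\Phi_j$, and suppress the argument $\alpha$. Then
$$S(t\gamma(\theta))\tilde\Phi(\theta)-\tilde\Phi(\theta+\alpha)=t^kR_k(\theta)+O(t^{k+1}).$$
Substitute $-\theta-\alpha$ for $\theta$. This negates $\gamma$ and, by evenness, exchanges the two values of $\tilde\Phi$. The left side is therefore multiplied on the left by $-S(t\gamma(\theta))^{-1}$. It follows that $R_k(-\theta-\alpha)=-R_k(\theta)$, that is,
$$q^lr_{-l}=-r_l.\tag{4}$$
In particular $r_0=0$, and the equation for $\Phi_k$ is solved by
$$\Phi_k=\sum_{0<|l|\le k}\frac{r_l(\alpha)}{q^l-1}\,e^{il\theta}.$$

Every term of $R_k$ contains a factor $\gamma$, so by (2) each quotient is a Laurent polynomial in $q$. Division by $q^l-1$ does not enlarge the range of exponents, which gives the degree bounds.

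By (4), the coefficients of $e^{il\theta}$ and $e^{-il\theta}$ agree, so $\Phi_k$ is even in $\theta$. Finally, $\gamma$ and $R_k$ are invariant under $(\alpha,\theta)\mapsto(-\alpha,-\theta)$. The same then holds for $\Phi_k$, so it is even in $\alpha$ too. ∎

*Proof of (1) and of the upper bound in Theorem 1.* Put
$$g(\alpha)=\Phi(\alpha,\pi)\,\Phi(\alpha,0)^{-1}.$$
Since $2p\delta\le p^3/2<n$, Lemma 4(i) applies.

Differentiate (3) in $\alpha$ at $\alpha=0$. The terms $\partial_\alpha\Phi$ cancel, leaving
$$\partial_\theta\Phi(0,\theta)=\tfrac12t\sin\theta\,H\,\Phi(0,\theta).$$
Solving from $0$ to $\pi$ gives $g(0)=e^{tH}$.

For $0<a<n$, the number $m_a$ is an integer and $m_a\alpha_a$ is an odd multiple of $\pi$. Iterating (3) gives
$$g(\alpha_a)=S\big(t\gamma(\alpha_a,(m_a-1)\alpha_a)\big)\cdots S\big(t\gamma(\alpha_a,0)\big).$$
These steps form a palindrome, because $\cos(\pi-\theta)=-\cos\theta$. Inverting the product therefore just negates the steps. Lemma 4(i) now gives (1).

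The blocks $a$ and $n-a$ coincide, so the whole product is palindromic. For each $m=1,2,4,\dots,n/2$, exactly $m$ indices have $m_a=m$. The number of factors is thus $\sum m^2=(n^2-1)/3$.

Taking $S(z)=e^{zA/2}e^{zB}e^{zA/2}$ gives fewer than $p^6$ exponentials. For general $p$, round up to a multiple of four. ∎

## 4. The quadratic barrier

All our lower bounds use one functional. Given a splitting and a time $T$, define
$$\mathcal E(F)=\frac12\sum_{j=1}^N\pm\big(F(x_j,y_j)-F(x_{j-1},y_{j-1})\big)-\frac12\int_0^T(F_x-F_y)(t,t)\,dt,$$
with sign $+$ if $X_j=A$ and sign $-$ if $X_j=B$. In the coordinates $u=(x+y)/2$ and $v=x-y$, it takes the form
$$\mathcal E(F)=\sum_{j=0}^Nw_jF(u_j,v_j)-\int_0^T\partial_vF(u,0)\,du,\qquad|w_j|\le1.\tag{5}$$

**Lemma 6.**

(i) If a splitting with complex coefficients has order $p$, and $T=1$, then $\mathcal E$ annihilates all polynomials of degree at most $p$.

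(ii) If a real splitting is $(T,\varepsilon)$-accurate on $2\times2$ matrices and $T\ge1$, then
$$|\mathcal E(e^{i(ax+by)})|\le4(N+T)\sqrt\varepsilon\qquad\text{for }a,b\in[-1,1].$$

*Proof.* Let $Z_\phi$ be the orthogonal projection onto $(\sin\phi,\cos\phi)$. Take $A=iaZ_0$ and $B=ibZ_\phi$, and let $D(\phi)=W(A,B)-e^{TH}$. We have
$$e^{cB}=1+(e^{icb}-1)Z_\phi,\qquad \partial_\phi Z_\phi|_{\phi=0}=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
With $F=e^{i(ax+by)}$, the product rule and Duhamel's formula give
$$D'(0)_{12}=\sum_{j:X_j=B}\big(F(x_j,y_j)-F(x_{j-1},y_{j-1})\big)-\int_0^TF_y(t,t)\,dt .$$
Rotating $A$ instead of $B$ gives the corresponding expression with $A$ and $F_x$. Half the difference of the two expressions is $\mathcal E(F)$.

In case (i), the Taylor series of $D(\phi)$ in $(a,b)$ vanishes through degree $p$ for every $\phi$. The same therefore holds for $\mathcal E(F)$, which proves (i).

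In case (ii), $\|D\|\le\varepsilon$. Each factor of $W$ is unitary, and its first two $\phi$-derivatives have norms at most $2$ and $4$, whatever its coefficient. The second derivative of $e^{TH}$ has norm at most $T^2+2T$. Thus $\|D''\|\le4(N+T)^2$. Taylor's formula with step $\sqrt\varepsilon/(N+T)$ gives $\|D'(0)\|\le4(N+T)\sqrt\varepsilon$. ∎

The next argument divides by a coordinate that is nonzero at the relevant points. The same idea underlies the computation of the Waring rank of monomials in [6].

*Proof of the lower bound in Theorem 1.* Consistency puts the first and last vertices on the line $v=0$. So at most $N-1$ vertices lie off this line. The polynomials
$$\sum_{i=0}^{p-1}v^if_i(u),\qquad\deg f_i\le\min(i,p-1-i),$$
form a space of dimension $\lfloor(p+1)^2/4\rfloor$. If this exceeds $N-1$, some nonzero member vanishes at every vertex off the line.

Let $k$ be least with $f_k\ne0$. Put
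$$Q=\sum_{i\ge k}v^{i-k}f_i(u),\qquad F=v\,Q\,\bar f_k(u),$$
where the bar conjugates coefficients. Then $\deg F\le1+(p-1-k)+k=p$, and $F$ vanishes at every vertex. By Lemma 6(i) and (5),
$$0=\mathcal E(F)=-\int_0^1|f_k(u)|^2\,du,$$
a contradiction. ∎

## 5. Lower bounds for accuracy

We now make the preceding argument quantitative and local. Vertices may be arbitrarily close to the line $v=0$. To handle this, we replace the first nonzero coefficient by the coefficient that dominates at a small scale $r$.

**Proposition 7.** Let $\lambda$ be sufficiently large, and let $1\le T\le e^{3\lambda}$. Let $\mathcal E$ be any functional of the form (5) with real points. Suppose
$$|\mathcal E(e^{i(\xi u+\zeta v)})|\le e^{-\lambda}\qquad\text{for }|\xi|,|\zeta|\le\tfrac12 .$$
Then $N+1\ge c_0T\lambda/\log\lambda$, where $c_0=1/5200$.

*Proof.* Suppose not. For the Fourier transform $F$ of a finite measure, let $\|F\|_*$ be the total variation of that measure. This norm is submultiplicative and dominates the supremum norm. By hypothesis,
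$$|\mathcal E(F)|\le e^{-\lambda}\|F\|_*\quad\text{if $F$ has frequencies in }[-\tfrac12,\tfrac12]^2.\tag{6}$$

*Step 1: a sparse interval.* If $T\le\lambda^2$, take $I=[0,T]$ and call every point *near*. Otherwise divide $[0,T]$ into equal intervals of length $\ell\in[\lambda^2/2,\lambda^2]$. Call a point near an interval if its $u$-coordinate is at distance less than $\ell$ from that interval. Each point is near at most three intervals. Choose an interval $I$ with the fewest near points.

In both cases $\ell=|I|\in[1,\lambda^2]$, and there are at most $3c_0\ell\lambda/\log\lambda\le\lambda^3$ near points. Every other point satisfies $\operatorname{dist}(u_j,I)\ge\lambda^2/2$. Call these points *far*.

*Step 2: functions concentrated near $I$.* Let $\operatorname{sinc}x=\sin(x)/x$ and $M=\lceil\lambda\rceil$. The function
$$\chi(u)=\operatorname{sinc}(u/8)\,\operatorname{sinc}^M\!\big(u/(8M)\big)$$
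has frequencies in $[-\frac14,\frac14]$, and $\|\chi\|_*=1$. Choose $d=\lfloor\ell/(8\pi)\rfloor+1\le\lambda^2$ points $t_i\in I$ with spacing $8\pi$. Let $\mathcal V$ be the real span of the functions $\chi(u-t_i)$.

Since $\chi(t_i-t_j)=\delta_{ij}$, this space has dimension $d$, and $|f|_{\mathcal V}=\max_i|f(t_i)|$ is a norm on it. For $f\in\mathcal V$,
$$\|f\|_*\le\lambda^2|f|_{\mathcal V},\qquad \int_If^2\ge\frac{|f|_{\mathcal V}^2}{4\lambda^2},\qquad |f(u_j)|\le e^{-3\lambda}|f|_{\mathcal V}\ \text{ at far points}.\tag{7}$$
The first bound is the triangle inequality. For the second, use $\|f'\|_\infty\le\lambda^2|f|_{\mathcal V}/4$ on a subinterval of $I$ of length $1/(2\lambda^2)$ adjacent to a maximizing $t_i$. The third follows from $\lambda^2(16M/\lambda^2)^M\le e^{-3\lambda}$.

*Step 3: the test function.* Put
$$D=\lfloor100c_0\lambda/\log\lambda\rfloor,\qquad s(v)=(4D+2)\sin\frac{v}{4D+2},\qquad r=\lambda^{-12}.$$
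Then $\|s\|_*\le\lambda$, and $(D+1)d$ exceeds the number of near points. So there are $f_0,\dots,f_D\in\mathcal V$, not all zero, with
$$\sum_{i=0}^Ds(v_j)^if_i(u_j)=0\quad\text{at every near point}.\tag{8}$$
Choose $k$ maximizing $r^k|f_k|_{\mathcal V}$, and normalize so that $|f_k|_{\mathcal V}=1$. Then $|f_i|_{\mathcal V}\le r^{k-i}$ for all $i$. Define
$$Q=\sum_{i\ge k}s(v)^{i-k}f_i(u),\qquad F=s(v)Q^2.$$
The frequencies of $F$ lie in $[-\frac12,\frac12]^2$, and $\partial_vF(u,0)=f_k(u)^2$.

*Step 4: estimates.* Consider a near point. If $|s|\le r$ there, then $|Q|\le(D+1)\lambda^2\le\lambda^3$. If $|s|>r$, then (8) gives $Q=-\sum_{i<k}s^{i-k}f_i$, so $|Q|\le\lambda^3r/|s|$. In either case $|F|\le\lambda^6r$. The near points therefore contribute at most $\lambda^{-3}$ to (5).

Next, by the choice of $c_0$,
$$\sum_{i\ge k}\lambda^{i-k}|f_i|_{\mathcal V}\le(D+1)\lambda^{13D}\le\lambda e^{\lambda/4}.$$
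With (7), this gives $\|F\|_*\le\lambda^7e^{\lambda/2}$. It also gives $|F|\le\lambda^3e^{-11\lambda/2}$ at each far point. There are at most $\lambda e^{3\lambda}$ far points, so they contribute at most $e^{-\lambda}$.

Combining (5), (6) and (7),
$$\frac1{4\lambda^2}\le\int_0^Tf_k^2\le\lambda^{-3}+e^{-\lambda}+\lambda^7e^{-\lambda/2}.$$
This is false for large $\lambda$. ∎

*Proof of Theorem 2(b).* We may assume $N\le TL^2$. Since $\varepsilon\le T^{-3}$, we have $T\le e^{L/4}$ and $T\sqrt\varepsilon\le e^{-L/8}$. Lemma 6(ii) gives
$$|\mathcal E(e^{i(ax+by)})|\le e^{-L/10}\qquad\text{for }a,b\in[-1,1].\tag{9}$$
These frequencies include all $|\xi|,|\zeta|\le\frac12$ in the coordinates $(u,v)$. Apply Proposition 7 with $\lambda=L/10$. ∎

*Proof of Theorem 2(c).* We may assume $N\le L^2$, so (9) holds. Put
$$k=\lfloor L/(100\log L)\rfloor,\qquad\Lambda=k/(20RT).$$
If $\Lambda\le1$, the claim follows from (b). Suppose $\Lambda>1$.

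Fix $a,b\in[-1,1]$, and consider the entire function $E(z)=\mathcal E(e^{iz(ax+by)})$. Confinement gives $|E(z)|\le L^3e^k$ on $|z|=10\Lambda$. By Cauchy's estimate, its Taylor polynomial $E_k$ of degree $k$ satisfies
$$|E(z)-E_k(z)|\le L^3\Big(\frac{e|z|}{10\Lambda}\Big)^k\qquad\text{for }|z|\le\Lambda.$$
Chebyshev's growth inequality gives $|E_k(\Lambda)|\le(2\Lambda)^k\max_{[-1,1]}|E_k|$. Using (9) and $(2\Lambda)^k\le e^{L/100}$, we obtain
$$|E(\Lambda)|\le e^{L/100-L/10}+2L^3(e/5)^k\le e^{-k/2}.$$

The functional $F\mapsto\mathcal E(F(\Lambda\,\cdot))$ has the form (5), with dilated points and time $\Lambda T=k/(20R)$. Proposition 7 with $\lambda=k/2$ gives $N+1\ge ck^2/(R\log k)$, as required. ∎

## 6. A nearly optimal splitting

We combine Theorem 1, at order about $\log L$, with Lemma 4(ii). The high order lets one polygon cover a time interval of length $L$.

Let $p$ be the least positive multiple of four with $4p^62^{-p}\le1/L$, and put $\nu=p^6=O(\log^6L)$. Let $U(z)$ be the splitting (1) built from Strang steps. It has at most $\nu$ exponentials, with coefficients of modulus at most $1$. It is palindromic, so $U(-z)=U(z)^{-1}$.

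For $|z|\le1/(4\nu)$ we have $\|U(z)-1\|\le e^{1/4}-1$ and $\|U'(z)\|\le2\nu$. On this disc,
$$K(z)=z^{-1}\log U(z)$$
is holomorphic, even, of norm at most $2\nu$, and skew-Hermitian for real $z$. Since $K(z)=H+O(z^p)$, Schwarz's lemma gives
$$\|K(z)-H\|\le4\nu2^{-p}\le1/L\qquad\text{for }|z|\le1/(8\nu).\tag{10}$$

Write $U(h)^s=e^{shK(h)}$. We approximate these fractional powers by switching the step on smoothly. A smooth auxiliary time serves a similar purpose in [10].

**Lemma 8.** There is an absolute constant $0<c_1\le1/16$ with the following property. Let $0<h\le c_1/\nu$ and $s\in[0,1]$. Let $M$ be large, and put $J=\lceil2M\log M\rceil$. Then $U(h)^s$ is within $Ce^{-M}$ of a product of $4J+2$ factors $U(z_j)$, where the $z_j\in[-h,h]$ do not depend on $A,B$.

*Proof.* Let $\sigma(w)=1/(1+e^{-\sinh w})$ on $|\operatorname{Im}w|\le\frac14$. There
$$|\operatorname{Im}\sinh w|\le\tfrac14+\tfrac13|\operatorname{Re}\sinh w|.$$
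If $|\operatorname{Re}\sinh w|\le1$, the denominator of $\sigma$ has real part at least $1$. Otherwise it has modulus at least $1-1/e$. So $\sigma$ is holomorphic, $|\sigma|\le2$, and
$$|1-\sigma(w)|=|\sigma(-w)|\le2e^{-\frac12\sinh\operatorname{Re}w}\qquad\text{for }\operatorname{Re}w\ge0.$$

For complex $s$ with $|\operatorname{Im}s|\le M/4$, define
$$W_m(s)=\prod_{j=-m}^mU\Big(h\,\sigma\Big(\frac{j+s}M\Big)\Big),\qquad \Psi_m(s)=U(h)^{-m-s}W_m(s),$$
with larger $j$ to the left. Compare the $j$th factor with the unitary matrix $U(h)$ if $j\ge0$, and with $1$ if $j<0$. For $0\le\operatorname{Re}s\le1$, the difference has norm at most
$$4\nu h\exp\Big(-\tfrac12\sinh\frac{|j+\operatorname{Re}s|}M\Big).\tag{11}$$
On any compact part of the strip, the same bound holds for all large $|j|$. Hence $\Psi_m$ converges locally uniformly to a holomorphic function $\Psi$. Shifting the index $j$ shows that $\Psi(s+1)=\Psi(s)$.

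The bounds (11) sum to at most $C\nu hM$. Also $\|U(h)^{-m-s}\|\le e^{3hM/4}$, since $\|K(h)\|\le3$. If $c_1$ is small, it follows that $\|\Psi\|\le e^{M/2}$ on the strip. By shifting the contour, the $k$th Fourier coefficient of $\Psi$ has norm at most
$$e^{M/2-\pi|k|M/2}\le e^{-|k|M}\qquad(k\neq0).$$
Thus $\|\Psi(s)-\Psi(0)\|\le Ce^{-M}$ for real $s$.

For $s\in[0,1]$ all factors are unitary, and summing (11) over $|j|>J$ gives $\|\Psi_J(s)-\Psi(s)\|\le e^{-M}$. Therefore
$$W_J(s)W_J(0)^{-1}=U(h)^{J+s}\,\Psi_J(s)\Psi_J(0)^{-1}\,U(h)^{-J}=U(h)^s+O(e^{-M}).\qquad∎$$

*Proof of Theorem 2(a).* Divide $[0,T]$ into $\lceil T/L\rceil$ intervals of equal length $\tau\le L$. Put
$$M=2L,\qquad J=\lceil2M\log M\rceil,\qquad n=2\lceil2L\rceil,\qquad h=\frac{c_1\tau}{\nu J}\le\frac{c_1}\nu,$$
$$g(\alpha)=\exp\big(\tau K(h\sin(\alpha/2))\big).$$
Since $K$ is even, $g$ is even and $2\pi$-periodic. Also $g(0)=e^{\tau H}$. On $|\operatorname{Im}\alpha|\le2$, (10) shows that the exponent is within $1$ of the skew-Hermitian matrix $\tau H$. Hence $\|g^{\pm1}\|\le e$ there.

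By Lemma 4(ii), $e^{\tau H}$ is within $Ce^{-2L}$ of the alternating product of the unitary matrices
$$g(2\pi a/n)=U(h_a)^{\tau/h_a},\qquad h_a=h\sin(\pi a/n),\qquad0<a<n.$$
Implement the integer part of each power directly and the fractional part by Lemma 8. The total error over all intervals is at most $CTne^{-2L}\le\varepsilon$.

The number of exponentials per interval is at most
$$\nu\sum_{a=1}^{n-1}\Big(\frac\tau{h_a}+4J+2\Big)=O(\nu^2Jn\log n)=O(L^2\log^{14}L).$$
Multiplying by $\lceil T/L\rceil$ gives the stated length.

It remains to check confinement. Lemma 8 applied to scalars shows that each block moves both coordinates by $\pm\tau+O(e^{-M})$. The signs alternate within each interval. The absolute values of the coefficients in one factor $U(h_a)$, or in one fractional power, sum to at most $(4J+2)\nu h\le\tau$. So all coordinates lie in $[-\tau-1,\,T+\tau+1]\subset[-3T,3T]$. ∎

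## 7. The semiclassical Schrödinger equation

*Proof of Theorem 3.* Constants may now depend on $d,T,\mu,V$. Write $\|\psi\|$ for the $L^2$ norm, and put $\|\psi\|_w=\|e^{\mu|P|}\psi\|$. Functions with finite weighted norm are smooth, and all the flows preserve smoothness. This justifies the finite expansions below.

*Step 1: stability.* The operator $A$ commutes with the weight. Moreover,
$$\|e^{\mu|P|}Be^{-\mu|P|}-B\|\le\hbar^{-1}\sum_k|\hat V(k)|(e^{\mu\hbar|k|}-1)\le\|V\|_\mu.$$
So the flows of $A$, $B$ and $H$, which are unitary on $L^2$, increase $\|\cdot\|_w$ by a factor of at most $e^{C|t|}$.

*Step 2: commutators.* We need a quantitative form of the height reduction of [11]. We claim that every commutator $Z=[X_p,[\dots,[X_1,X_0]]]$ with $X_i\in\{A,B\}$ satisfies
$$\|Z\psi\|\le\hbar^{-1}(Cp^2)^{p+1}\|\psi\|_w.\tag{12}$$
Put $b=2(p+2)/\mu$. For $Q=\sum_{|\beta|\le p+2}f_\beta(x)P^\beta$, define $|Q|_s=\sum_\beta\|f_\beta\|_sb^{|\beta|}$. Since $\|P^\beta\psi\|\le b^{|\beta|}\|\psi\|_w$, we have $\|Q\psi\|\le|Q|_0\|\psi\|_w$. Leibniz's rule gives
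$$[A,fP^\beta]=(i\hbar\Delta f-2\nabla f\cdot P)P^\beta,$$
$$[B,fP^\beta]=if\sum_{0\ne\kappa\le\beta}\binom\beta\kappa\hbar^{|\kappa|-1}\big((-i\partial)^\kappa V\big)P^{\beta-\kappa}.$$
Neither operation introduces a negative power of $\hbar$, and each raises the degree in $P$ by at most one.

The first formula gives $|[A,Q]|_{s-\mu/p}\le Cp^2|Q|_s$. For the second, use
$$\|\partial^\kappa V\|_\mu\le|\kappa|!\,\mu^{-|\kappa|}\|V\|_{2\mu},\qquad \sum_{|\kappa|=j}\binom\beta\kappa\le\frac{(p+2)^j}{j!}.$$
For $0\le s\le\mu$, these give $|[B,Q]|_s\le\|V\|_{2\mu}\sum_{j\ge1}2^{-j}|Q|_s$. Start from $|\hbar X_0|_\mu\le Cp^2$ and apply these bounds $p$ times. This proves (12).

*Step 3: the error.* Let $4\mid p$, and let $U(t)=e^{tY_N}\cdots e^{tY_1}$, with $Y_j=c_jX_j$, be the splitting (1). Then $\ell:=\sum|c_j|\le p^6$. We use the remainder expansion of [7]. We have $U'=\mathcal H(t)U$, where
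$$\mathcal H(t)=\sum_je^{t\operatorname{ad}Y_N}\cdots e^{t\operatorname{ad}Y_{j+1}}Y_j .$$
Expand the conjugations from the innermost outwards by Taylor's formula with integral remainder. Stop expanding each term when its total degree reaches $p$.

By the order conditions, the terms of degree less than $p$ sum to $H$. The remaining terms are integrals of operators $EZE^{-1}$, where $Z$ is as in (12) and $E$ is a product of flows of total duration at most $\ell t$. By the multinomial theorem, their absolute weights sum to at most $\ell(\ell t)^p/p!$. Duhamel's formula, Step 1 and (12) give
$$\|(U(t)-e^{tH})\psi\|\le e^{C\ell t}\,\frac{(Cp^2\ell t)^{p+1}}{\hbar\,(p+1)!}\,\|\psi\|_w .$$

Take $t=T/r$, where $r=\lceil C'p^7\rceil$ and $C'$ is large. The right side is then at most $\hbar^{-1}2^{-p}\|\psi\|_w$. Telescoping along the exact solution gives
$$\|(U(t)^r-e^{TH})\psi\|\le r\,e^{CT}\hbar^{-1}2^{-p}\|\psi\|_w .$$
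A choice $p=O(\log(2/(\hbar\varepsilon)))$ makes this at most $\varepsilon\|\psi\|_w$. The length is at most $rp^6=O(p^{13})$. ∎
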